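\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Var}{Var}

\title{A Uniform Spectral Gap for Binary Collisions with\\ Vector-Valued Logconcave Spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ particles with states in $\R^n$, where each pair is resampled at rate one conditionally on its sum. Sharp spectral gap estimates for such collision processes have relied on an explicit algebraic structure, or on monotone couplings that need scalar states. We show that convexity alone is enough, for any number $n$ of conserved quantities. First, for every logconcave one-particle law and every value of the conserved sum, the gap lies between $N/\mathrm{poly}(n)$ and $N/2$. No smoothness, strong convexity or boundedness is assumed. Second, the gap remains of order $N$, uniformly in the conserved sum, under bounded perturbations of the potential. Third, we deduce that the nearest-neighbor dynamics on a box of side $L$ relaxes in time of order $L^2$, uniformly over all convex potentials. This covers the Gibbs sampler for random walk bridges in $\R^n$. We also obtain a stable form of the Dembo--Kagan--Shepp inequality for all logconcave vectors. The proof groups particles into blocks and controls three blocks with the Euclidean metric near equilibrium and with the local metric of the Cram\'er transform elsewhere.
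\end{abstract}

\tableofcontents

\section{Introduction}

Markov chains that move a conserved quantity between two sites at a time appear in kinetic theory, in models of heat conduction, and in Monte Carlo simulation of polymers and random tables. The prototype is Kac's model of a gas~\cite{Kac56}. Kac conjectured that it relaxes after a bounded number of collisions per particle, however many particles there are. This was proved by Janvresse~\cite{Jan01}, and the exact gap was found in~\cite{Mas03,CCL03}.

Caputo~\cite{Cap08} placed Kac's model in a general family of binary collision processes. One fixes a one-particle law, and a collision resamples two particles from it given their conserved total. He showed that a strict inequality for three particles implies the analogue of Kac's conjecture for all $N$. That inequality can be checked when the three-particle operator is explicitly known. It is natural to ask whether a structural hypothesis can replace such computations:
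\begin{quote}
\emph{Does the analogue of Kac's conjecture hold for every logconcave one-particle law on $\R^n$, with a constant independent of the law and of the conserved total?}
\end{quote}

For $n=1$ there is a useful order structure. Increasing the sum of two independent logconcave variables stochastically increases both of them, and Caputo, Labb\'e and Lacoin~\cite{CLL22} use monotonicity to find the gap on a path. Our concern is $n\ge2$, as with a gas that conserves momentum and energy or a polymer in three-dimensional space. No such order is then available, and new degeneracies occur. For example, take the uniform law on a triangle and put one particle inside each side. The three particles can slide back and forth along their sides with their sum fixed, but no two of them have such a two-sided move. To our knowledge the question above was open for every $n\ge2$. We answer it affirmatively, with polynomial dependence on $n$.

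\subsection{Problem Setup and Notations}

\paragraph{One-particle laws} For $b\ge0$, let $\cC_n(b)$ be the set of probability densities
\[
\mu(x)\propto \one_K(x)\,e^{-V(x)-\psi(x)},\qquad x\in\R^n,
\]
where $K$ is a nonempty open convex set, $V:K\to\R$ is convex, $\int_K e^{-V}<\infty$, and $\psi$ is Borel with $|\psi|\le b$. We put $V=+\infty$ outside $K$. Thus $\cC_n(0)$ is the class of all logconcave densities. We write $\mu_m$ for the density of the average of $m$ independent samples from $\mu$. By Pr\'ekopa's theorem, $\mu\in\cC_n(b)$ implies $\mu_m\in\cC_n(mb)$, with the same set $K$. A random vector is \emph{isotropic} if it has mean zero and identity covariance.

\paragraph{Canonical measures} For $N\ge2$ and $\rho\in K$, let $\nu=\nu^\mu_{N,\rho}$ be the probability measure on the affine space $\{x\in(\R^n)^N:\sum_i x_i=N\rho\}$ with density proportional to $\prod_i\mu(x_i)$. It is invariant under permutations of the particles. Unless stated otherwise, norms and variances of functions refer to $L^2(\nu)$.

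\paragraph{Other notation} For $A\subseteq[N]$, let $P_A$ be the conditional expectation given $(x_l)_{l\notin A}$, and let $Q_A=I-P_A$. Both are orthogonal projections, and $Q_A\preceq Q_{A'}$ if $A\subseteq A'$. We abbreviate $Q_{\{i,j\}}$ to $Q_{ij}$. The Euclidean norm is $|\cdot|$. The letters $c,C$ denote positive absolute constants that may change from line to line, unless a dependence is indicated.

\subsection{The Binary Collision Process}

A \emph{collision} of particles $i$ and $j$ is the following update:
\[
u=\frac{x_i+x_j}{2},\qquad \text{draw $h$ with density}\propto\mu(u+h)\,\mu(u-h),\qquad (x_i,x_j)\leftarrow(u+h,u-h).
\]
Its transition operator is $P_{\{i,j\}}$. If every pair collides at rate one, the generator is $-H$, where $H=\sum_{i<j}Q_{ij}$. The Dirichlet form and the spectral gap are
\[
\cE(f)=\sum_{i<j}\norm{Q_{ij}f}^2,\qquad
\gamma_N(\mu,\rho)=\inf_{\Var f>0}\frac{\cE(f)}{\Var f},\qquad
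\gamma_N(\mu)=\inf_{\rho\in K}\gamma_N(\mu,\rho).
\]
Each particle collides at rate $N-1$, so the analogue of Kac's conjecture says that $\gamma_N$ is of order $N$.

We use two invariances. Applying one invertible affine map to all particles does not change the gap. Adding an affine function to $V$ does not change $\nu$.

\subsection{Main Contributions}

Our first result is the bound $\gamma_N(\mu)\ge c\,n^{-C}N$ for all logconcave $\mu$ on $\R^n$. The order in $N$ is optimal. The exponent $C$ that we obtain is very large, and we do not know whether any dependence on $n$ is needed.

The second result allows bounded perturbations of the potential, such as the double well $(|x|^2-1)^2$. The constant then depends only on $n$ and on the size of the perturbation.

Finally, we give two consequences. One is the diffusive relaxation time for vector-valued spins on boxes. The other is a gap between the first and second nontrivial singular values in the Dembo--Kagan--Shepp inequality, uniform over logconcave laws on $\R^n$.

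\subsection{Paper Organization}

Section~\ref{sec:related} discusses earlier work. Section~\ref{sec:results} states the results and the four lemmas behind them. The two lemmas that use convexity are proved in Section~\ref{sec:convex}. Section~\ref{sec:proofs} proves the other two and completes the argument, and Section~\ref{sec:disc} lists open questions. The appendix contains a local limit theorem.

\section{Related Works}\label{sec:related}

\subsection{Collision Processes}

Besides Kac's original model, the gap is known for three-dimensional Maxwellian molecules~\cite{CGL08}, and for the exponential law on the half-line, where $\gamma_N=(N+1)/3$ (see~\cite{Cap08,CQS26}). Kim, Quattropani and Sau~\cite{KQS25} and Caputo, Quattropani and Sau~\cite{CQS26} treat gamma laws on arbitrary weighted graphs. In all of these models the generator preserves polynomials of each degree, which fails for a general logconcave law.

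The closest results are the three-particle criterion of~\cite{Cap08} and the theorem of~\cite{CLL22} on scalar convex potentials. Sasada~\cite{Sas13} showed how to pass from the complete graph to lattices. Table~\ref{tab} compares these results with ours.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|c|}
\hline
Reference & One-particle law & Graph & Spectral gap\\
\hline
\cite{Mas03,CCL03} & Kac's model & complete & $(N+2)/4$\\
\cite{CGL08} & Maxwellian molecules in $\R^3$ & complete & order $N$\\
\cite{KQS25,CQS26} & gamma laws on $\R_+$ & any & order of one-particle gap\\
\cite{CLL22} & convex potentials on $\R$ & path & $1-\cos(\pi/N)$\\
Theorem~\ref{th:main} & any logconcave law on $\R^n$ & complete & $\ge N/\mathrm{poly}(n)$\\
Corollary~\ref{cor:box} & any logconcave law on $\R^n$ & box $[L]^d$ & $\ge 1/(dL^2\,\mathrm{poly}(n))$\\
\hline
\end{tabular}
\caption{Spectral gaps when each edge is updated at rate one.}
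\label{tab}
\end{table}

\subsection{Convex Potentials and Gibbs Samplers}

Conservative \emph{diffusions} with convex or perturbed convex potentials are studied in~\cite{LPY02,Cap03,BCE13,BM13}. For convex potentials their gap is now determined up to a constant by the covariance matrix, since the Kannan--Lov\'asz--Simonovits conjecture has been proved (see~\cite{BKL26}). Such Poincar\'e inequalities do not bound the gap of the collision process. Indeed, $\cE$ is a bounded form and cannot dominate a gradient form. We use only the classical Poincar\'e inequality of~\cite{KLS95,Bob99}, and only for boundedly many particles.

General bounds for Gibbs samplers on convex bodies~\cite{NS22,LaV23} lose powers of the total dimension, which is $n(N-1)$ here. The sharp bounds of~\cite{ALZ24} assume a smooth and strongly convex potential.

Several steps of our proof come from earlier work. Lemma~\ref{lem:finite} is a finite-size criterion of Knabe's type~\cite{Kna88}, and its case $k=3$ is Caputo's. The reduction of three particles to one correlation operator follows~\cite{CCL03}. That block averages can be controlled by a local Cram\'er theorem is central to the two-scale method of~\cite{GOVW09}. The self-concordance of logarithmic Laplace transforms is due to Bubeck and Eldan~\cite{BE19}. The new ingredients are Lemmas~\ref{lem:few} and~\ref{lem:three}, which hold uniformly over logconcave laws, and their combination.

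\section{Main Results}\label{sec:results}

\subsection{Logconcave Spins}

\begin{theorem}\label{th:main}
There are absolute constants $c,C>0$ such that, with $\kappa_n=c\,n^{-C}$,
\[
\kappa_nN\le\gamma_N(\mu,\rho)\le \frac N2
\]
for all $n\ge1$, all $\mu\in\cC_n(0)$, all $N\ge2$ and all $\rho\in K$.
\end{theorem}

We mention two instances.

\paragraph{Gases with internal energy} Let $\varepsilon:\R^3\to\R$ be a convex kinetic energy with $e^{-\varepsilon}$ integrable, and let $a\ge0$. The density proportional to $(w-\varepsilon(v))^ae^{-w}$ on $\{(v,w):w>\varepsilon(v)\}$ is logconcave. Here $v$ is the momentum of a molecule and $w$ its total energy, and collisions conserve both. The choice $\varepsilon(v)=|v|^2/2$ gives the Borgnakke--Larsen model~\cite{BL75} with constant collision rate, and $\varepsilon(v)=\sqrt{1+|v|^2}$ gives a relativistic version. Theorem~\ref{th:main} gives a gap of at least $cN$, with one constant for all $\varepsilon$, $a$, total momenta and total energies.

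\paragraph{Convex bodies} If $\mu$ is uniform on a convex body $K$, then $\nu$ is uniform on the $N$-tuples in $K$ with centroid $\rho$. The bound depends neither on the shape of $K$ nor on the distance from $\rho$ to its boundary.

\subsection{Extension to Bounded Perturbations}

\begin{theorem}\label{th:pert}
For every $n\ge1$ and $b\ge0$ there is $\kappa(n,b)>0$ such that $\gamma_N(\mu)\ge\kappa(n,b)N$ for all $\mu\in\cC_n(b)$ and all $N\ge2$.
\end{theorem}

The usual perturbation argument would lose a factor exponential in $N$. Our proof needs it only for a number of particles that depends on $n$ and $b$.

\subsection{Boxes and Conditional Expectations}

Index the particles by the box $[L]^d$, so that $N=L^d$, and let only nearest neighbors collide, each pair at rate one. Denote the resulting gap by $\gamma^{\rm box}(\mu,\rho)$.

\begin{corollary}[diffusive relaxation]\label{cor:box}
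For all $\mu\in\cC_n(0)$, $\rho\in K$, $d\ge1$ and $L\ge2$,
\[
\frac{\kappa_n}{2dL^2}\le\gamma^{\rm box}(\mu,\rho)\le1-\cos\frac\pi L.
\]
For $\mu\in\cC_n(b)$ the same holds with $\kappa(n,b)$ in place of $\kappa_n$.
\end{corollary}

When $d=1$, the partial sums $x_1+\dots+x_j$ form a random walk bridge in $\R^n$, and a collision resamples one of its vertices given the two neighbors. So the order $L^2$ found in~\cite{CLL22} for scalar interfaces holds for vector-valued ones, whatever the convex potential and the endpoint.

Next let $X,X'$ be independent with law $\mu$. Dembo, Kagan and Shepp~\cite{DKS01} showed that $\Var\E[g(X)\mid X+X']\le\frac12\Var g(X)$, and affine functions attain equality. The next singular value governs Fisher information in the central limit theorem~\cite{Joh20}. The bound on it that comes from~\cite{JB04} requires finite Fisher information, which excludes, for instance, uniform laws.

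\begin{corollary}[stable Dembo--Kagan--Shepp inequality]\label{cor:dks}
If $\mu\in\cC_n(0)$ and $g\in L^2(\mu)$ is orthogonal to all affine functions, then
\[
\Var\E[g(X)\mid X+X']\le\frac{1-\kappa_n}{2}\,\Var g(X).
\]
\end{corollary}

\subsection{Main Lemmas and Proof Outline}

We do not verify Caputo's condition $\gamma_3>1$ for $\mu$ itself. We verify it for blocks of particles, and handle the interior of a block by a separate estimate.

\begin{lemma}[Few particles]\label{lem:few}
For $\mu\in\cC_n(b)$ and $k\ge2$, we have $\gamma_k(\mu)\ge c\,e^{-4kb}\,n^{-6}k^{-12}$.
\end{lemma}

This bound is uniform in $\mu$ but decays with $k$. The idea is that moving two particles towards each other is always allowed and never increases a convex energy. A round of such moves creates room for adding noise, and after adding noise a Euclidean Poincar\'e inequality applies.

\begin{lemma}[Three blocks]\label{lem:three}
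There is $m_0(n,b)$, with $m_0(n,0)\le Cn^9$, such that $\gamma_3(\mu_m)\ge5/4$ for all $\mu\in\cC_n(b)$ and $m\ge m_0(n,b)$.
\end{lemma}

For a Gaussian law, $\gamma_3=3/2$. A central limit theorem alone cannot give Lemma~\ref{lem:three}, because a spectral gap is sensitive to sets of arbitrarily small measure. We show that any triple far from equilibrium lies in one of two events. Each of them is unlikely \emph{conditionally on one of the blocks, wherever that block is}. This is enough to bound their contribution in operator norm.

The last two lemmas use only the product structure of $\nu$ and the positivity of the gap.

\begin{lemma}[Coarse graining]\label{lem:coarse}
For $\mu\in\cC_n(b)$, $m\ge1$ and $M\ge2$,
\[
\gamma_{Mm}(\mu)\ge\frac12\,\gamma_{2m}(\mu)\,\min\Big\{\gamma_M(\mu_m),\frac{M-1}2\Big\}.
\]
\end{lemma}

\begin{lemma}[Finite-size criterion]\label{lem:finite}
For $\mu\in\cC_n(b)$ and $3\le k\le N$,
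\[
\gamma_N(\mu)\ge1+\frac{N-2}{k-2}\big(\gamma_k(\mu)-1\big).
\]
\end{lemma}

Lemmas~\ref{lem:three} and~\ref{lem:finite} make $\gamma_M(\mu_m)$ grow linearly in $M$. By Lemmas~\ref{lem:few} and~\ref{lem:coarse}, $\gamma_k(\mu)\ge2$ for some $k$ independent of $\mu$. A second use of Lemma~\ref{lem:finite} then covers all larger $N$.

\section{Combining Euclidean and Barrier Geometry}\label{sec:convex}

We first collect the known results that we need.

\begin{fact}[Section 5 of \cite{LV07}]\label{fact:lv}
Let $Z$ be isotropic and logconcave in $\R^n$. Its density is at most $2^{8n}n^{n/2}$. For every unit vector $e$, the density of $\langle Z,e\rangle$ is at most $1$. For $s>1$, we have $\Pp(|Z|>s\sqrt n)\le e^{1-s}$. In particular, the moments of $\langle Z,e\rangle$ of each fixed order are bounded by absolute constants.
\end{fact}

\begin{fact}[\cite{KLS95,Bob99}]\label{fact:poincare}
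If $X$ is a logconcave random vector and $F$ is bounded and Lipschitz, then $\Var F(X)\le C\,\E|X|^2\;\E|\nabla F(X)|^2$.
\end{fact}

For $\mu\in\cC_n(b)$, let $\Lambda(\theta)=\log\int e^{\langle\theta,x\rangle}\mu(x)\,dx$, and let $\Phi$ be its Legendre transform, the \emph{Cram\'er transform} of $\mu$. The domain of $\Lambda$ is open, since an integrable logconcave function decays exponentially. Hence $\nabla\Lambda$ is a diffeomorphism from this domain onto $K$~\cite[Chapter 9]{BN78}. For $u\in K$, let $\mu^u$ be the exponential tilt of $\mu$ with mean $u$, and let $\Sigma_u$ be its covariance. The tilting parameter is $\nabla\Phi(u)$, and $\nabla^2\Phi(u)=\Sigma_u^{-1}$. Define the local norm
\[
\norm{h}_u=|\Sigma_u^{-1/2}h|.
\]

\begin{fact}[\cite{BE19,NN94}]\label{fact:sc}
Let $\mu\in\cC_n(0)$, $u\in K$ and $r=\norm{v-u}_u<1$. Then $v\in K$, and
\[
(1-r)\norm h_u\le\norm h_v\le(1-r)^{-1}\norm h_u\qquad\text{for all }h\in\R^n.
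\]
\end{fact}

Indeed, a centered logconcave real variable $Y$ satisfies $|\E Y^3|\le2(\E Y^2)^{3/2}$~\cite{BE19}. Applied to the tilts of $\mu$, this says that the closed convex function $\Lambda$ is self-concordant. Its Legendre transform is then self-concordant as well, and Fact~\ref{fact:sc} is the standard comparison of Hessians on a Dikin ellipsoid~\cite[Theorems 2.1.1 and 2.4.1]{NN94}.

The following local limit theorem is proved in Appendix~\ref{app}. Let $\phi_n$ be the standard Gaussian density on $\R^n$.

\begin{lemma}\label{lem:llt}
Let $A\ge1$ and $0<\delta<1/2$. Let $Z$ be isotropic in $\R^n$ with density at most $(An)^n$. Suppose that, for every unit vector $e$, the variable $\langle Z,e\rangle$ has density at most $A$ and third absolute moment at most $A$. Let $r_m$ be the density of $m^{-1/2}(Z_1+\dots+Z_m)$, where the $Z_i$ are independent copies of $Z$. If $m\ge C(A,\delta)\,n^3$, then $r_m$ is continuous and
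\[
\sup|r_m-\phi_n|\le\delta\,(2\pi)^{-n/2}.
\]
\end{lemma}

By Fact~\ref{fact:lv}, every isotropic logconcave vector satisfies these hypotheses with an absolute constant $A$.

\subsection{A Gap for Few Particles}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
We first treat $b=0$.

\paragraph{Step 1: normalization} Translate so that $\rho=0$, and subtract a supporting affine function so that $V\ge V(0)=0$. The set $\{u:V(u)\le1,\ V(-u)\le1\}$ is convex, symmetric and bounded, and it is a neighborhood of $0$. By John's theorem, after a linear change of variables it contains $[-1,1]^n$ and lies in the open ball of radius $2n$. By convexity,
\begin{equation}\label{eq:john}
V\le1\text{ on }[-1,1]^n,\qquad |u|\le2n\big(1+\max\{V(u),V(-u)\}\big)\text{ for all }u.
\end{equation}
Identify $E=\{x\in(\R^n)^k:\sum_ix_i=0\}$ with $\R^{D}$, $D=n(k-1)$, through the first $k-1$ particles. Put $W(x)=\sum_{i=1}^kV(x_i)$, so that $\nu$ has density $p\propto e^{-W}$. Let $X\sim\nu$.

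For $0<s<1$ we have $W((1-s)x)\le(1-s)W(x)$, and a change of variables gives $\E e^{sW(X)}\le(1-s)^{-D}$. Taking $s=1/(2D)$ yields $\E W(X)^2\le CD^2$. The point $-x_i/(k-1)$ is the average of the other particles, so $V(\pm x_i/(k-1))\le W(x)$ for both signs. By~\eqref{eq:john}, $|x_i|\le2nk(1+W(x))$. Therefore
\begin{equation}\label{eq:second}
\E|X|^2\le Cn^4k^5.
\end{equation}

\paragraph{Step 2: contraction creates room} Let $\theta=1/(4nk^2)$. Let $T_{ij}$ be the linear map that replaces $(x_i,x_j)$ by
\[
\big((1-\theta)x_i+\theta x_j,\ \theta x_i+(1-\theta)x_j\big).
\]
It does not increase $W$, and its determinant on $E$ is $(1-2\theta)^n$. A product of at most $\binom k2$ such maps has determinant at least $1-\theta nk^2=3/4$. So the image of $X$ under any such product has density at most $\frac43p$.

Let $T$ be the product of all the $T_{ij}$, $i<j$, in a fixed order. It acts through a doubly stochastic $k\times k$ matrix whose entries are at least $\theta(1-\theta)^{\binom k2}\ge\theta/2$. With $\epsilon=k\theta/2=1/(8nk)$, this matrix equals $\frac\epsilon k\one\one^\top+(1-\epsilon)T'$ for a doubly stochastic $T'$. Hence $Tx=(1-\epsilon)T'x$ on $E$, and $W(T'x)\le W(x)$ by Jensen's inequality.

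Suppose $v\in E$ has all $k$ components in $[-\epsilon,\epsilon]^n$. By convexity and~\eqref{eq:john},
\[
W(Tx+v)\le(1-\epsilon)W(x)+\epsilon W(v/\epsilon)\le W(x)+\tfrac18.
\]
So $TX+v$ has density at most $\frac43e^{1/8}p\le2p$.

\paragraph{Step 3: a path of pair moves} Let $U=(U_1,\dots,U_{k-1})\in\R^D$ be independent of $X$, with independent real coordinates of density $\cos^2(\pi t/2)$ on $[-1,1]$. Put $\sigma=\epsilon/k$. Starting from $X^0=X$, apply the factors of $T$ one at a time. Then, for $i=1,\dots,k-1$, add $\sigma U_i$ to particle $i$ and subtract it from particle $k$.

This gives configurations $X^0,\dots,X^\ell$ with $\ell\le k^2$ and $X^\ell=TX+\sigma U$. By Step 2, each has density at most $2p$. Step $s$ of the path changes only one pair $e_s$, and each pair is used at most twice.

Let $f$ be a bounded Borel function on $E$. Since $P_{e_s}f$ depends only on the particles outside $e_s$,
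\[
f(X^{s})-f(X^{s-1})=Q_{e_s}f(X^{s})-Q_{e_s}f(X^{s-1})\quad\text{almost surely}.
\]
The right side has second moment at most $8\norm{Q_{e_s}f}^2$. By Cauchy--Schwarz,
\begin{equation}\label{eq:delta}
\Delta:=\E\big(f(X)-f(TX+\sigma U)\big)^2\le16k^2\,\cE(f).
\end{equation}

\paragraph{Step 4: smoothing} Put $G(y)=\E f(y+\sigma U)$ and $F=G\circ T$. Then $\norm{f-F}^2\le\Delta$. If $\zeta$ is the density of $U$, then for any constant $a$,
\[
\nabla G(y)=-\sigma^{-1}\,\E\big[(f(y+\sigma U)-a)\,\nabla\log\zeta(U)\big].
\]
The coordinates of $\nabla\log\zeta(U)$ are independent and centered, with variance $\pi^2$. Bessel's inequality gives
\[
|\nabla G(y)|^2\le\pi^2\sigma^{-2}\,\E(f(y+\sigma U)-a)^2.
\]
Take $y=Tx$ and $a=f(x)$. The map $T$ contracts the Euclidean norm of $(\R^n)^k$, so its operator norm on $\R^D$ is at most $\sqrt k$. Hence $\E|\nabla F(X)|^2\le k\pi^2\sigma^{-2}\Delta$, where $\sigma^{-2}=64n^2k^4$. Fact~\ref{fact:poincare}, \eqref{eq:second} and~\eqref{eq:delta} now give
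\[
\Var f\le2\norm{f-F}^2+2\Var F\le Cn^6k^{10}\Delta\le Cn^6k^{12}\,\cE(f).
\]
Bounded functions are dense in $L^2(\nu)$, so the lemma holds for $b=0$.

\paragraph{Step 5: perturbations} For general $b$, the ratio between $\nu$ and the canonical measure of $e^{-V}$ lies in $[e^{-2kb},e^{2kb}]$. Both $\Var f$ and $\norm{Q_{ij}f}^2$ are squared distances from $f$ to a fixed class of functions. Each therefore changes by a factor of at most $e^{2kb}$.
\end{proof}

\subsection{A Gap for Three Blocks}

Let $(X,Y,Z)$ have a three-particle canonical law, and define
\[
\beta=\sup\big\{\E\,g(X)g(Y):\ \E g(X)=0,\ \E g(X)^2=1\big\}.
\]

\begin{lemma}\label{lem:corr}
The gap of the three-particle system is at least $2-\max\{2\beta,1/2\}$.
\end{lemma}

\begin{proof}
With three particles, a collision is the conditional expectation given the remaining particle. On centered functions, therefore, $H=3I-\mathcal A\mathcal A^*$, where
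\[
\mathcal A(g_1,g_2,g_3)=g_1(X)+g_2(Y)+g_3(Z)
\]
acts on triples of centered functions of one particle.

Let $B(g,g')=\E\,g(X)g'(Y)$, a symmetric bilinear form. Expanding $\norm{\mathcal A(g,g,g)}^2\ge0$ gives $B(g,g)\ge-\frac12\norm g^2$. Write $g_i=\bar g+g_i'$ with $\bar g=(g_1+g_2+g_3)/3$. Then
\[
\norm{\mathcal A(g_1,g_2,g_3)}^2=\sum_i\norm{g_i}^2+6B(\bar g,\bar g)-\sum_iB(g_i',g_i').
\]
Since $\sum_i\norm{g_i}^2=3\norm{\bar g}^2+\sum_i\norm{g_i'}^2$, we obtain $\norm{\mathcal A}^2\le1+\max\{2\beta,1/2\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
Let $(X,Y,Z)\sim\nu^{\mu_m}_{3,\rho}$. By Lemma~\ref{lem:corr}, it suffices to prove $\beta\le3/8$. We first treat $b=0$.

Replace $\mu$ by its tilt $\mu^\rho$ and apply an affine map. We may then assume that $\rho=0$ and that $\mu$ is isotropic. Thus $\Phi(0)=0$, $\nabla\Phi(0)=0$ and $\norm\cdot_0=|\cdot|$.

Fix a small absolute constant $\delta>0$, to be chosen at the end. The constants in $O(\cdot)$ do not depend on $\delta$. Choose $t=C(\delta)n^{3/2}$ so that
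\begin{equation}\label{eq:t}
3\cdot2^{n/2}e^{1-t/\sqrt n}\le\delta,\qquad t^2\ge n/\delta,
\end{equation}
and put $\tau=t/\sqrt m$. If $m\ge C'(\delta)n^9$, then Lemma~\ref{lem:llt} applies with error $\delta$, and
\begin{equation}\label{eq:tau}
\tau\le1/16,\qquad m\tau^3\le\delta,\qquad n\tau\le\delta.
\end{equation}

For $u\in K$, let $r^u_m$ be the density in Lemma~\ref{lem:llt} for the isotropic image of $\mu^u$ under $x\mapsto\Sigma_u^{-1/2}(x-u)$. Undoing the tilt gives the exact formula
\begin{equation}\label{eq:tilt}
\mu_m(u+h)=m^{n/2}(\det\Sigma_u)^{-1/2}\,e^{-m\Phi(u)-m\langle\nabla\Phi(u),h\rangle}\;r^u_m\big(\sqrt m\,\Sigma_u^{-1/2}h\big).
\end{equation}

\paragraph{Step 1: two conditionally unlikely events} Define
\[
A_1=\big\{\norm{Y-Z}_{(Y+Z)/2}>2\tau\big\},\qquad A_2=\big\{\norm{X-Z}_{(X+Z)/2}>2\tau\big\}.
\]
Given $X$, the midpoint $u=(Y+Z)/2=-X/2$ is a fixed point of $K$. The linear terms in~\eqref{eq:tilt} cancel in the product $\mu_m(u+h)\mu_m(u-h)$. So the vector $\sqrt m\,\Sigma_u^{-1/2}(Y-Z)/2$ has conditional density proportional to $r^u_m(w)\,r^u_m(-w)$.

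By Lemma~\ref{lem:llt}, the normalizing integral satisfies
\[
\int r^u_m(w)r^u_m(-w)\,dw=2^{-n/2}r^u_{2m}(0)\ge2^{-n/2}(1-\delta)(2\pi)^{-n/2},
\]
and $r^u_m\le(1+\delta)(2\pi)^{-n/2}$ everywhere. Hence
\begin{equation}\label{eq:tail}
\Pp(A_1\mid X)\le3\cdot2^{n/2}\int_{|w|>t}r^u_m(w)\,dw\le\delta.
\end{equation}
The last step uses Fact~\ref{fact:lv} for the isotropic logconcave density $r^u_m$, together with~\eqref{eq:t}. The bound holds whatever the value of $X$. By symmetry, $\Pp(A_2\mid Y)\le\delta$.

\paragraph{Step 2: outside these events the triple is near the origin} Suppose that neither $A_1$ nor $A_2$ occurs. With $u=(Y+Z)/2$ we have $\norm{Z-u}_u\le\tau$. Fact~\ref{fact:sc} gives $\norm{Y-Z}_Z\le2\tau/(1-\tau)\le3\tau$. In the same way, $\norm{X-Z}_Z\le3\tau$. Since $X+Y+Z=0$,
\[
-Z=\tfrac13(X-Z)+\tfrac13(Y-Z),\qquad X=\tfrac23(X-Z)-\tfrac13(Y-Z).
\]
Thus $\norm Z_Z\le2\tau$ and $\norm X_Z\le3\tau$, and likewise $\norm Y_Z\le3\tau$. Applying Fact~\ref{fact:sc} to the points $Z$ and $0$ yields
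\[
|X|,\ |Y|\le\frac{3\tau}{1-2\tau}\le4\tau.
\]

Let $\mathcal B=\{x:|x|\le4\tau\}$, and let $\mathcal D$ be the event $\{X\in\mathcal B,\ Y\in\mathcal B\}$. We have shown that $\mathcal D^c\subseteq A_1\cup A_2$, so $\Pp(\mathcal D^c)\le2\delta$.

Now fix $g$ with $\E g(X)=0$ and $\E g(X)^2=1$. By Cauchy--Schwarz and~\eqref{eq:tail},
\[
\E\big[|g(X)g(Y)|\one_{A_1}\big]\le\big(\E[g(X)^2\,\Pp(A_1\mid X)]\big)^{1/2}\le\sqrt\delta.
\]
The same bound holds for $A_2$, with the roles of $X$ and $Y$ exchanged. Therefore
\begin{equation}\label{eq:outside}
\E\big[|g(X)g(Y)|\one_{\mathcal D^c}\big]\le2\sqrt\delta.
\end{equation}

\paragraph{Step 3: Gaussian comparison near the origin} For $|u|\le8\tau\le1/2$, Fact~\ref{fact:sc} gives $u\in K$ and $\nabla^2\Phi(u)=I_n+O(|u|)$ in operator norm. Hence
\[
\Phi(u)=|u|^2/2+O(\tau^3),\qquad\log\det\Sigma_u=O(n\tau).
\]
By~\eqref{eq:tilt} with $h=0$, Lemma~\ref{lem:llt} and~\eqref{eq:tau},
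\begin{equation}\label{eq:gauss}
\mu_m(u)=(1+O(\delta))\,(m/2\pi)^{n/2}e^{-m|u|^2/2}\qquad\text{for }|u|\le8\tau.
\end{equation}

Let $\bar\Pp$ and $\bar\E$ refer to three independent $\mathcal N(0,I_n/m)$ vectors conditioned to have sum zero. Under $\bar\Pp$ we have $X\sim\mathcal N(0,\frac2{3m}I_n)$, and given $X=x$ we have $Y\sim\mathcal N(-x/2,\frac1{2m}I_n)$. Chebyshev's inequality and~\eqref{eq:t} give
\begin{equation}\label{eq:cheb}
\bar\Pp(X\notin\mathcal B)\le\delta,\qquad\bar\Pp(Y\notin\mathcal B\mid X=x)\le\delta\quad\text{for }x\in\mathcal B.
\end{equation}
By~\eqref{eq:gauss}, the two joint densities of $(X,Y)$ are proportional on $\mathcal B\times\mathcal B$ up to a factor $1+O(\delta)$. Both give this set mass $1-O(\delta)$. So their ratio on $\mathcal B\times\mathcal B$ is $1+O(\delta)$.

Put $g_0=g\one_{\mathcal B}$. From~\eqref{eq:cheb} and the comparison of densities,
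\[
\bar\E g_0(X)^2\le(1-\delta)^{-1}\,\bar\E[g(X)^2\one_{\mathcal D}]\le1+O(\delta).
\]
For the same reasons, and because $\E g(X)=0$,
\[
|\bar\E g_0(X)|\le|\E[g(X)\one_{\mathcal D}]|+O(\delta)=|\E[g(X)\one_{\mathcal D^c}]|+O(\delta)=O(\sqrt\delta).
\]
Under $\bar\Pp$, the Gaussian vectors $X$ and $Y$ have correlation $-1/2$. Their conditional expectation operator acts on Hermite polynomials of degree $j$ as multiplication by $(-1/2)^j$. Consequently,
\begin{align*}
\E[g(X)g(Y)\one_{\mathcal D}]&\le\bar\E[g_0(X)g_0(Y)]+O(\delta)\\
&\le(\bar\E g_0(X))^2+\tfrac14\bar\E g_0(X)^2+O(\delta)\le\tfrac14+O(\delta).
\end{align*}
Together with~\eqref{eq:outside}, this gives $\beta\le\frac14+O(\sqrt\delta)$. We choose $\delta$ so that the right side is at most $3/8$. This proves the lemma for $b=0$.

\paragraph{Step 4: perturbations} Logconcavity was used above in three places: the hypotheses of Lemma~\ref{lem:llt}, Fact~\ref{fact:sc}, and the last inequality of~\eqref{eq:tail}. We check each of them for $\mu\in\cC_n(b)$.

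Every tilt of $\mu$ is within a factor $e^{2b}$ of the corresponding logconcave tilt of $e^{-V}$. In every direction, the two variances agree up to a factor $e^{2b}$. The two means differ by at most $e^b$ standard deviations of the logconcave tilt. By Fact~\ref{fact:lv}, the isotropic images of all the $\mu^u$ satisfy the hypotheses of Lemma~\ref{lem:llt} with a constant $A=A(b)$.

Their third moment bound shows that $A^2\Lambda$, and hence $A^2\Phi$, is self-concordant. So Fact~\ref{fact:sc} holds with $r=A\norm{v-u}_u$.

In~\eqref{eq:tail}, use Chebyshev's bound $n/t^2$ for the integral, and choose $t=t(n,\delta)$ with $3\cdot2^{n/2}n/t^2\le\delta$. Finally, take $m$ so large that Lemma~\ref{lem:llt} applies and that $A\tau\le1/16$, $Am\tau^3\le\delta$ and $An\tau\le\delta$. Steps 1--3 then hold as written, with $\tau$ replaced by $A\tau$ in the distortion factors and error terms that come from Fact~\ref{fact:sc}.
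\end{proof}

\section{Proofs of Main Results}\label{sec:proofs}

For $A\subseteq[N]$, put $H_A=\sum_{\{i,j\}\subseteq A}Q_{ij}$. Given the particles outside $A$, those in $A$ have a canonical law. Hence, for $|A|\ge2$,
\begin{equation}\label{eq:fiber}
H_A\succeq\gamma_{|A|}(\mu)\,Q_A,\qquad H_A^2\succeq\gamma_{|A|}(\mu)\,H_A.
\end{equation}

\subsection{From Blocks to All System Sizes}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
Let $N=Mm$, and partition $[N]$ into blocks $B_1,\dots,B_M$ of size $m$. The vector $S$ of block averages has law $\nu^{\mu_m}_{M,\rho}$. Given $S$, the blocks are independent. For centered $f$, write $f=f_0+f_1$ with $f_0=\E[f\mid S]$.

The projection $P_{B_a\cup B_{a'}}$ maps functions of $S$ to functions of $S$, and on them it acts as a collision for $\mu_m$. Being self-adjoint, it also preserves their orthogonal complement. So the form
\[
\mathcal F(f)=\sum_{a<a'}\norm{Q_{B_a\cup B_{a'}}f}^2
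\]
satisfies $\mathcal F(f)=\mathcal F(f_0)+\mathcal F(f_1)$, and $\mathcal F(f_0)\ge\gamma_M(\mu_m)\norm{f_0}^2$. Next, $Q_{B_a\cup B_{a'}}\succeq\frac12(Q_{B_a}+Q_{B_{a'}})$. The Efron--Stein inequality, applied conditionally on $S$, therefore gives
\[
\mathcal F(f_1)\ge\frac{M-1}2\sum_a\norm{Q_{B_a}f_1}^2\ge\frac{M-1}2\norm{f_1}^2.
\]
Combining these bounds with~\eqref{eq:fiber},
\[
\gamma_{2m}(\mu)\min\Big\{\gamma_M(\mu_m),\frac{M-1}2\Big\}\norm f^2\le\sum_{a<a'}\langle f,H_{B_a\cup B_{a'}}f\rangle.
\]
Average over a uniformly random partition. The expected number of sets $B_a\cup B_{a'}$ containing a given pair of particles is
\[
\binom M2\frac{2m(2m-1)}{N(N-1)}=\frac{(M-1)(2m-1)}{Mm-1}\le2.
\]
So the average of the right side is at most $2\cE(f)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:finite}]
Write $H^2=H+R_1+R_0$. Here $R_1$ is the sum of $Q_eQ_{e'}$ over ordered pairs of edges sharing exactly one particle, and $R_0$ is the sum over disjoint edges. Collisions of disjoint pairs commute, so $R_0\succeq0$. Counting the $k$-sets that contain given edges,
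\[
\sum_{|A|=k}H_A^2=\binom{N-2}{k-2}H+\binom{N-3}{k-3}R_1+\binom{N-4}{k-4}R_0,
\]
where the last term is absent if $k=3$. By~\eqref{eq:fiber}, the left side is at least $\gamma_k(\mu)\binom{N-2}{k-2}H$. The coefficient of $R_0$ is at most that of $R_1$. It follows that
\[
R_1+R_0\succeq\frac{N-2}{k-2}(\gamma_k(\mu)-1)H,\qquad\text{so}\qquad H^2\succeq\Big(1+\frac{N-2}{k-2}(\gamma_k(\mu)-1)\Big)H.
\]
By Lemma~\ref{lem:few}, the kernel of $H$ consists of the constants. The spectral theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:pert}]
By symmetry of the collision law, $P_{\{i,j\}}x_i=(x_i+x_j)/2$. So each coordinate of $x_1-\rho$ is an eigenfunction of $H$ with eigenvalue $N/2$. This proves the upper bound.

For the lower bound, let $\mu\in\cC_n(b)$ and $m=m_0(n,b)$. Lemma~\ref{lem:three}, and Lemma~\ref{lem:finite} for $\mu_m$ with $k=3$, give
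\[
\gamma_M(\mu_m)\ge1+\frac{M-2}4\ge\frac M4\qquad\text{for }M\ge3.
\]
By Lemma~\ref{lem:coarse}, $\gamma_{Mm}(\mu)\ge M\gamma_{2m}(\mu)/8$.

Let $\omega(k)\le1$ be the lower bound in Lemma~\ref{lem:few}, which decreases in $k$. Choose $M=\lceil16/\omega(2m)\rceil$ and $k=Mm$. Then $k$ depends only on $n$ and $b$, and $\gamma_k(\mu)\ge2$. For $N\ge k$, Lemma~\ref{lem:finite} gives
\[
\gamma_N(\mu)\ge1+\frac{N-2}{k-2}\ge\frac Nk.
\]
For $N<k$, Lemma~\ref{lem:few} gives $\gamma_N(\mu)\ge\omega(k)\ge\omega(k)N/k$. This proves Theorem~\ref{th:pert} with $\kappa(n,b)=\omega(k)/k$.

If $b=0$, then $m\le Cn^9$ and $k\le Cn^{123}$. So $k/\omega(k)$ is bounded by a polynomial in $n$, which proves Theorem~\ref{th:main}.
\end{proof}

\subsection{Nearest-Neighbor Dynamics}

\begin{proof}[Proof of Corollary~\ref{cor:box}]
We use the standard moving particle argument, as in~\cite{Sas13}. For an edge $e$, let $\tau_e$ be the unitary operator that exchanges its two particles. Since $\tau_eP_e=P_e$, we have $\norm{f-\tau_ef}\le2\norm{Q_ef}$.

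Let $e_1,\dots,e_\ell$ be a self-avoiding lattice path from $i$ to $j$. The permutation $\tau=\tau_{e_{\ell-1}}\cdots\tau_{e_1}$ satisfies $Q_{ij}=\tau^{-1}Q_{e_\ell}\tau$. Hence
\[
\norm{Q_{ij}f}\le\norm{Q_{e_\ell}f}+\norm{f-\tau f}\le2\sum_{s=1}^\ell\norm{Q_{e_s}f},
\]
and so $\norm{Q_{ij}f}^2\le4\ell\sum_s\norm{Q_{e_s}f}^2$. Choose the paths that correct one lattice coordinate at a time. Then $\ell\le dL$, and each edge lies on at most $L^{d+1}/2$ paths. Therefore
\[
\cE(f)\le2dL^{d+2}\sum_e\norm{Q_ef}^2.
\]
The lower bound follows from Theorem~\ref{th:main} or~\ref{th:pert} with $N=L^d$. For the upper bound, each coordinate of $\sum_{i\in[L]^d}\cos\big(\pi(i_1-\frac12)/L\big)\,x_i$ is an eigenfunction with eigenvalue $1-\cos(\pi/L)$.
\end{proof}

\subsection{The Second Singular Value}

\begin{proof}[Proof of Corollary~\ref{cor:dks}]
Assume that $\mu$ is isotropic and $\E g(X)^2=1$. For independent $X_i\sim\mu$, put
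\[
W_N=N^{-1/2}\sum_{i\le N}X_i,\qquad F_N=N^{-1/2}\sum_{i\le N}g(X_i),\qquad\chi_N(W_N)=\E[F_N\mid W_N].
\]
Let
\[
\Delta=\E\Var\big(g(X)+g(X')\mid X+X'\big)=2-4\Var\E[g(X)\mid X+X'].
\]
Applying Theorem~\ref{th:main} conditionally on $W_N$ gives
\[
1-\E\chi_N(W_N)^2\le\frac1{\kappa_nN}\binom N2\frac\Delta N\le\frac\Delta{2\kappa_n}.
\]
It remains to show that $\E\chi_N(W_N)^2\to0$, since then $\Delta\ge2\kappa_n$.

Let $r_N$ be the density of $W_N$, let $\varphi$ be the characteristic function of $X$, and put $\hat g(\eta)=\E[g(X)e^{i\langle\eta,X\rangle}]$. The Fourier transform of $\chi_Nr_N$ is
\[
\sqrt N\,\hat g(\xi/\sqrt N)\,\varphi(\xi/\sqrt N)^{N-1}.
\]
Orthogonality to affine functions and Fact~\ref{fact:lv} give $|\hat g(\eta)|\le\min\{1,C|\eta|^2\}$. By the bounds~\eqref{eq:cf1} and~\eqref{eq:cf2} below, this transform tends to zero in $L^1$. So $\chi_Nr_N\to0$ uniformly. By Lemma~\ref{lem:llt}, $r_N\to\phi_n$ uniformly, and hence $\chi_N(W_N)\to0$ in probability.

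Finally, $F_N$ converges in law to a standard Gaussian and $\E F_N^2=1$. Thus the variables $F_N^2$ are uniformly integrable, and so are the variables $\chi_N(W_N)^2\le\E[F_N^2\mid W_N]$. The claim follows.
\end{proof}

\section{Discussions}\label{sec:disc}

The main question left open is whether $\kappa_n$ can be replaced by an absolute constant. We know no example against this. The exponential law shows that such a constant could not exceed $1/3$. Our argument cannot decide the matter, because both the local limit theorem and the contraction step lose powers of $n$. It would suffice to prove that the correlation $\beta$ of Lemma~\ref{lem:corr} stays uniformly below $1/2$ for logconcave laws, without forming blocks.

Our laws have densities, so gases without internal energy are not covered. There the one-particle law lives on the graph of the kinetic energy. Lemma~\ref{lem:few} would need a new proof, since two particles cannot be moved towards each other along that graph.

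Finally, we have studied only the spectral gap. Mixing times from a worst-case start, and cutoff as in~\cite{CLL22}, remain to be understood for vector-valued spins.

\appendix
\section{A Local Limit Theorem}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:llt}]
This is the classical Fourier argument, with the dimension tracked. Constants in this proof may depend on $A$. Let $\varphi$ be the characteristic function of $Z$. By Taylor's formula there are $t_0,C_1>0$ such that
\begin{equation}\label{eq:cf1}
\varphi(\eta)=e^{-|\eta|^2/2+z(\eta)},\qquad|z(\eta)|\le C_1|\eta|^3\le|\eta|^2/4\qquad\text{for }|\eta|\le t_0.
\end{equation}

For $|\eta|\ge t_0$, let $Y=\langle Z_1-Z_2,\eta/|\eta|\rangle$. Its density is at most $A$, and $\Pp(|Y|\le2)\ge1/2$. For small $a>0$ and $s\ge t_0$, the set $\{y\in[-2,2]:\cos(sy)>1-a\}$ consists of $O(1+s)$ intervals of length $O(\sqrt a/s)$. We may therefore fix $a$ so that its total length is at most $1/(4A)$ for all such $s$. Then $\cos(|\eta|Y)\le1-a$ with probability at least $1/4$. Together with Plancherel's theorem, this gives
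\begin{equation}\label{eq:cf2}
|\varphi(\eta)|^2=\E\cos(|\eta|Y)\le1-\frac a4\quad\text{for }|\eta|\ge t_0,\qquad\int|\varphi|^2\le(2\pi An)^n.
\end{equation}

By Fourier inversion, it suffices to prove that
\[
\int\big|\varphi(\xi/\sqrt m)^m-e^{-|\xi|^2/2}\big|\,d\xi\le\delta(2\pi)^{n/2}.
\]
Choose $R=C(\delta)\sqrt n$ so that
\[
\int_{|\xi|>R}e^{-|\xi|^2/4}\,d\xi\le(2\pi)^{n/2}2^ne^{-R^2/8}\le\frac\delta4(2\pi)^{n/2}.
\]
This bounds the Gaussian term on $\{|\xi|>R\}$. By~\eqref{eq:cf1}, it also bounds the integral of $|\varphi(\xi/\sqrt m)|^m$ over $\{R<|\xi|\le t_0\sqrt m\}$.

Now let $m\ge C(A,\delta)n^3$, so that in particular $R\le t_0\sqrt m$. On $\{|\xi|\le R\}$, the integrand is at most
\[
\big(e^{C_1R^3/\sqrt m}-1\big)e^{-|\xi|^2/2}\le\frac\delta4e^{-|\xi|^2/2}.
\]
Finally, \eqref{eq:cf2} gives
\[
\int_{|\xi|>t_0\sqrt m}|\varphi(\xi/\sqrt m)|^m\,d\xi\le m^{n/2}(1-a/4)^{(m-2)/2}(2\pi An)^n\le\frac\delta4.
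\]
Adding the four contributions proves the lemma.
\end{proof}

\end{document}
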